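\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\Sym}{\operatorname{Sym}}
\let\epsilon\varepsilon
\let\phi\varphi

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Monomialization of analytic maps along compact fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Monomialization, analytic maps, local blow ups, toroidal maps}

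\begin{abstract}
We prove that a real, complex or $p$-adic analytic map, which need not be proper or regular, can be made monomial near any compact subset of its source by blow ups with smooth centers, with all localization induced from the target. In the theorems of Cutkosky and of Belotto da Silva and Bierstone, the source is localized independently. An example shows that the blow ups cannot be made global on either side.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that an analytic map can be monomialized without cutting its fibers into pieces.

The ground field $\kk$ is $\RR$, $\CC$ or a finite extension of $\QQ_p$. Manifolds are $\kk$-analytic, Hausdorff and of pure dimension. The center of a blow up is always a nowhere dense closed submanifold. A local blow up is a blow up of an open subset, followed by the inclusion of that subset. A map has generic rank $\rho$ if its differential has rank $\rho$ on a dense set. Over $\RR$ and $\CC$, every map with connected source has a generic rank.

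\begin{Definition}\label{DefMon}
An analytic map $\phi:Y\to X$ of manifolds is \emph{monomial} if near each point of $Y$ and its image there are coordinates $y_j$ and $x_i$, not necessarily centered, in which
$$
x_i=\prod_j y_j^{c_{ij}}\quad(i\le\rho),\qquad x_i=0\quad(i>\rho),
$$
where $(c_{ij})$ is a matrix of natural numbers of rank $\rho$.
\end{Definition}

Cutkosky proved that a complex analytic map becomes monomial at the center of a given \'etoile over $Y$ after local blow ups of $Y$ and $X$ \cite[Theorem 1.2]{C1}. He deduced that a neighborhood of a point of $Y$ is covered by finitely many monomialized pieces, in both the complex and the real case \cite[Theorems 1.3 and 1.4]{C1}. In this process $Y$ is repeatedly replaced by a small neighborhood of one point. Different points of a fiber of $\phi$ therefore receive unrelated blow ups, of both $Y$ and $X$.

We allow only the following operations. The main cases are that $K$ is compact, and that $\phi$ is proper and $K=Y$.

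\begin{Definition}\label{DefTr}
Suppose that $\phi:Y\to X$ is an analytic map of manifolds and $K\subset Y$ is a closed set which is proper over $X$. A \emph{transformation} of $(\phi,K)$ is a finite sequence of steps of the following kinds.
\begin{enumerate}
\item[(a)] Blow up $Y$, and replace $K$ by its preimage.
\item[(b)] Blow up $X$ along a center whose ideal becomes invertible on $Y$, and replace $\phi$ by its lift.
\item[(c)] Replace $X$ by an open subset $U$, $K$ by $K\cap\phi^{-1}(U)$, and $Y$ by an open neighborhood of this set in $\phi^{-1}(U)$.
\end{enumerate}
\end{Definition}

Thus a point of $K$ is discarded only when its image is discarded. Here is the main theorem.

\begin{Theorem}\label{Main}
Suppose that $\phi:Y\to X$ is an analytic map of manifolds of generic rank $\rho$, that $K\subset Y$ is closed and proper over $X$, that $L\subset X$ is compact, and that $\cI$ is a coherent ideal sheaf on $Y$ with nonzero stalks. Then there are finitely many transformations of $(\phi,K)$, giving diagrams
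$$
\begin{array}{rcl}
Y_i&\stackrel{\phi_i}{\longrightarrow}&X_i\\
{\scriptstyle\beta_i}\downarrow&&\downarrow{\scriptstyle\alpha_i}\\
Y&\stackrel{\phi}{\longrightarrow}&X
\end{array}
$$
and sets $K_i\subset Y_i$ proper over $X_i$, with the following properties.
\begin{enumerate}
\item[1)] Each $\phi_i$ is monomial, and $\cI\cO_{Y_i}$ is generated by a monomial in the same local coordinates.
\item[2)] There are compact sets $L_i\subset X_i$ such that
$$
\bigcup_i\alpha_i(L_i)=L,\qquad \bigcup_i\beta_i\big(K_i\cap\phi_i^{-1}(L_i)\big)=K\cap\phi^{-1}(L).
$$
\item[3)] If $\rho=\dim X$ and $\cI=\cO_Y$, then $\phi_i$ is toroidal (Section \ref{Pre}) for simple normal crossings divisors $E_i\subset X_i$ and $D_i=\phi_i^{-1}(E_i)$, and $\alpha_i$, $\beta_i$ are open embeddings off these divisors.
\end{enumerate}
\end{Theorem}

Taking for $K$ a compact neighborhood of a point, and $L=\phi(K)$, gives Cutkosky's covering theorems. His theorem along an \'etoile, and singular spaces, are discussed in Remarks \ref{Etoile} and \ref{Sing}. For proper maps, both properness and the general fiber are preserved.

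\begin{Corollary}\label{Proper}
Suppose that $\phi:Y\to X$ is a proper analytic map of manifolds of generic rank $\dim X$. Then any compact subset of $X$ is covered by the images of compact subsets of finitely many sequences of local blow ups $X_i\to X$ with the following property. There are a sequence of local blow ups $Y_i\to Y$ and a proper toroidal lift $\phi_i:(Y_i,D_i)\to(X_i,E_i)$ of $\phi$ which agrees over $X_i\setminus E_i$ with the base change of $\phi$.
\end{Corollary}

One would like to dispense with step (c), at least on one side. This is impossible, even for a germ. Call a sequence of local blow ups of $\kk^n$ \emph{global} if it is the restriction, to an open subset, of a finite sequence of blow ups of a neighborhood of $0$.

\begin{Theorem}\label{Sharp}
Suppose that $\kk=\RR$ or $\CC$, and define $\phi:\kk^5\to\kk^5$ by
$$
\phi(a,b,c,u,w)=(a,\;b,\;c,\;au^2-bu,\;a\sin u-cu+w^2).
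$$
Suppose given finitely many sequences of local blow ups $\beta_i:Y_i\to\kk^5$ and $\alpha_i:X_i\to\kk^5$, monomial maps $\phi_i:Y_i\to X_i$ with $\alpha_i\phi_i=\phi\beta_i$, and compact sets $K_i\subset Y_i$ such that $\bigcup\beta_i(K_i)$ is a neighborhood of $0$. Then some $\beta_i$ is not global, and some $\alpha_i$ is not global.
\end{Theorem}

The closest earlier work, after \cite{C1}, is that of Belotto da Silva and Bierstone \cite{BB}. They reprove local monomialization, compatibly with divisors, and extend it to quasianalytic classes. Their blow ups are also local in the source. They show as well that a proper real analytic map cannot always be monomialized with global blow ups of the target. Theorem \ref{Sharp} adds that global blow ups of the source do not suffice even when the target is localized freely.

The form of Theorem \ref{Main} is modeled on the local flattening theorem of Hironaka, Lejeune and Teissier \cite{HLT}. For algebraic morphisms, global toroidalization by smooth blow ups was proven by Cutkosky in dimension three \cite{C3}. With more general modifications it is due to Abramovich and Karu \cite{AK}, and relatively canonical versions are due to Abramovich, Temkin and W{\l}odarczyk \cite{ATW,ATW2}. Enokizono and Hashizume \cite{EH} treat projective morphisms of complex spaces. Principalization on foliated spaces by weighted blow ups is proven in \cite{ABTW}.

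Temkin \cite{T} asks whether the key monomialization step of \cite{ATW} holds for arbitrary smooth analytic morphisms if the base may be changed by modifications and open covers. Proposition \ref{Stable} and Theorem \ref{Princ} give a result of this form for manifolds, near a compact subset of the source. We do not treat Berkovich spaces, and we do not claim that the centers in the target lie over the critical values of $\phi$.

\section{An outline of the proof}

As in \cite{C1} and \cite{BB}, we treat the components of $\phi$ one at a time. Suppose that the first few define a toroidal map $f:Y\to B$, and that $g$ is the next one. Let $F$ be the bundle of logarithmic vector fields tangent to the fibers of $f$. The use of $F$, and of the number of derivatives needed to make an ideal $F$-stable, comes from \cite{B,BB,ATW}.

In Section \ref{Dec} we show that an $F$-stable ideal becomes monomial after blow ups which come from $B$ or are combinatorial. This rests on Cutkosky's decomposition of series \cite{C2}, \cite[Section 7]{C1}.

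In Section \ref{SecPrinc} we make an arbitrary ideal monomial, and then the ideal of derivatives of $g$, with centers which are closed in a neighborhood of the whole compact fiber. The centers are defined by Jacobian extensions in the sense of Boardman \cite{Bo}, so no gluing is needed. The usual order reduction would require roots of monomials, as in \cite{ATW}. We avoid them by an induction on the number of independent vector fields which preserve the ideal. W{\l}odarczyk's homogenized ideal \cite{W} (see also \cite{Ko}) is preserved by vector fields of the form $t\,\partial/\partial t$. Once $t$ is a monomial, such a field no longer vanishes as a logarithmic vector field, and the number goes up.

In Section \ref{Mon} we modify $B\times\kk$ so that $(f,g)$ becomes toroidal, and we deduce Theorem \ref{Main}. Theorem \ref{Sharp} is proven in Section \ref{Ex}.

\section{Preliminaries on germs and toroidal maps}\label{Pre}

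A \emph{germ} is an analytic map $f:Y\to B$ with a point $b\in B$ and a compact set $K\subset f^{-1}(b)$. We may shrink $Y$ and $B$ around $K$ and $b$ at any time, and conditions on a germ are imposed at the points of $K$. Charts are polydiscs on which the functions under discussion are convergent power series. Ideals are of finite type, $V(I)$ is the set where $I$ is not the unit ideal, and $I$ is \emph{nonzero} if all of its stalks are nonzero. A function and its pull backs are denoted by the same letter.

A \emph{move} on a germ consists of finitely many steps (a) and (b). Each point $b'$ over $b$ then determines a \emph{successor} germ, whose compact set is the part of the preimage of $K$ which lies over $b'$. Given a property, consider the smallest class of germs which contains those having the property or having $K=\emptyset$, and which contains a germ as soon as it contains all of its successors under some move. For germs in this class we say that the property \emph{can be reached}. In other words, we choose the moves but not the points $b'$; compare the game in \cite{BB}. Auxiliary data are carried along, and constructions of this kind can be composed.

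A \emph{boundary} $D$ on $Y$ is a finite family of closed smooth hypersurfaces with normal crossings. We call them components, although they need not be connected. From now on a \emph{monomial} is a unit times a product of local equations of components, and an ideal is \emph{monomial} if each stalk is generated by one monomial. Centers have normal crossings with the boundary. The new boundary consists of the strict transforms and the exceptional divisor. In particular, blowing up a hypersurface changes only the boundary. A blow up is \emph{combinatorial} if its center is an intersection of components.

We use three known results.
\begin{enumerate}
\item[(R1)] Near a compact set, a nonzero ideal $I$ on a manifold with a boundary becomes monomial after finitely many blow ups with centers over $V(I)$ \cite{H1,BM2}.
\item[(R2)] A reduced analytic germ of pure dimension $\rho$ in a manifold has a smooth strict transform after finitely many blow ups with centers of dimension less than $\rho$ \cite{H1,BM2}.
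\item[(R3)] Two effective divisors supported on the boundary become \emph{comparable} after finitely many combinatorial blow ups: at each point, the equation of one divides that of the other \cite{Go}.
\end{enumerate}
A monomial in a chart is the equation of a global divisor supported on $D$. Thus (R3) applies to finitely many pairs of monomials given in charts, and it produces global centers.

Let $\cT_Y$ be the bundle of vector fields tangent to $D$. A map $f:(Y,D)\to(B,E)$ is a \emph{morphism of pairs} if monomials pull back to monomials. It is \emph{toroidal} if moreover $\cT_Y\to f^*\cT_B$ is surjective. The kernel $F=F_Y$ is then a vector bundle of rank $d=\dim Y-\dim B$, closed under the Lie bracket. We write $F_q$ for its stalk and $F|_q$ for its fiber at $q$. For a set $G$ of vector fields, $G(g)$ and $G(I)$ denote the ideals generated by the corresponding derivatives. Functions $w_1,\ldots,w_h$ vanishing at $q$ are \emph{$F$-independent} if $\det(\theta_iw_j)$ is a unit for some $\theta_1,\ldots,\theta_h\in F_q$.

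\begin{Lemma}\label{Normal}
Suppose that $f$ is a toroidal germ and $q\in K$. There are coordinates $x$ centered at $b$ and $(u,v,w)$ centered at $q$ such that $E=\{x_1\cdots x_l=0\}$, $D=\{u_1\cdots u_r=0\}$ and
\begin{equation}\label{NF}
x_i=c_iu^{\mu_i}\ \ (i\le l_0),\qquad x_i=u^{\mu_i}(c_i+v_i)\ \ (l_0<i\le l),\qquad x_i=v_i\ \ (i>l).
\end{equation}
Here $c_i\in\kk^*$, and $\mu_1,\ldots,\mu_{l_0}$ is a basis of the rational span of $\mu_1,\ldots,\mu_l$. Let $\Lambda$ be the set of integer vectors in this span. Then $F$ is generated by the fields $\partial/\partial w_j$ and
$$
\theta_\lambda=\sum_j\lambda_ju_j\,\partial/\partial u_j\qquad(\lambda\in\QQ^r,\ \lambda\perp\Lambda).
$$
Any given $F$-independent functions can be included among the $w_j$.
\end{Lemma}

\begin{proof}
For $i\le l$ write $x_i=c_iu^{\mu_i}\eta_i$ with $\eta_i(q)=1$, and order the $x_i$ suitably. After multiplying the $u_j$ by products of rational powers of $\eta_1,\ldots,\eta_{l_0}$, we have $\eta_i=1$ for $i\le l_0$. Define the $v_i$ by (\ref{NF}). Since $f$ is toroidal, the $dv_i$ are independent as logarithmic forms at $q$, and they remain so together with the differentials of $F$-independent functions. This means that these functions and the $u_j$ are part of a coordinate system. The description of $F$ follows.
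\end{proof}

Using $x_i/c_i$ for $i\le l_0$, and $c_i+v_i$ for $l_0<i\le l$, as coordinates, we see that a toroidal map is monomial.

\section{Two kinds of transformations}\label{Trans}

In this section and the next two, $f:(Y,D)\to(B,E)$ is a toroidal germ.

Suppose that a center is cut out by some equations of components and $h$ further coordinates, and that $e$ is an equation of the exceptional divisor. A computation in the charts of the blow up $\beta$ shows that
\begin{equation}\label{Jac}
\beta^*\omega=(\text{unit})\,e^h\omega',
\end{equation}
where $\omega$ and $\omega'$ generate the logarithmic forms of top degree. In particular $\cT_{Y'}=\beta^*\cT_Y$ for a combinatorial blow up.

A blow up of $Y$ is \emph{fiberwise} if the ideal $I_C$ of its center is locally $(w_1,\ldots,w_h)$ or $(w_1,\ldots,w_h,u_j)$, where the $w_i$ are $F$-independent and $u_j$ is an equation of a component.

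\begin{Lemma}\label{Fib}
After a fiberwise blow up, the map to $B$ is toroidal. A field $\theta\in F_q$ which preserves $I_C$ lifts to a section of $F'$. If $w_1,\ldots,w_k\in I_C$ are $F$-independent, then the $w_i/e$ are $F'$-independent at their common zeros.
\end{Lemma}

\begin{proof}
Since $du_j$ vanishes on $F|_q$, we may include $w_1,\ldots,w_k$ among the equations $w_i$ of the center, and these among the coordinates of Lemma \ref{Normal}. The map $f$ is the projection to $(u,v)$ followed by a toroidal map. The projection stays toroidal after the blow up, since at most one variable $u_j$ changes, and $du_j/u_j$ has residue $1$ along the exceptional divisor. A field tangent to $C$ and $D$ lifts to a logarithmic field, and the lift of $\theta$ annihilates $\cO_B$. At a common zero of the $w_i/e$ on the exceptional divisor, we may take for $e$ one of the remaining equations of $C$. In that chart the $w_i/e$ are coordinates on which $u$ and $v$ do not depend.
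\end{proof}

An ideal $I$ is \emph{simple of codimension $h$} if at each point of $V(I)$ it equals $(w_1,\ldots,w_h,m)$, where the $w_i$ and the equations of $D$ are part of a coordinate system, and $m$ is a monomial or, if $h\ge1$, zero.

\begin{Lemma}\label{Simple}
Suppose that $I$ is simple of codimension $h$. There is a sequence of blow ups, at each of which $I$ is replaced by $I\cO/e$, which ends with the unit ideal. The ideal of each center is locally $I$ or $I+(u_j)$, for the current $I$. The product of the factors $e^h$ in (\ref{Jac}) generates the $h$-th power of the pull back of $I$. If the $w_i$ are $F$-independent, the blow ups are fiberwise.
\end{Lemma}

\begin{proof}
The set where $m=0$ is open and closed in $V(I)$. Blowing it up removes it from $V(I)$. Next, for a component $D_j$, the set of points of $V(I)\cap D_j$ at which $u_j$ divides $m$ is open and closed in $V(I)\cap D_j$. It is thus a closed submanifold, with ideal $(w,u_j)=I+(u_j)$. If we blow it up, the new ideal is $(w/u_j,m/u_j)$ in the $u_j$-chart and is the unit ideal elsewhere. Cover $V(I)\cap K$ by finitely many charts. Each such blow up with nonempty center lowers the sum, over these charts, of the degrees of $m$, so the process ends. The remaining assertions follow from the form of the centers and Lemma \ref{Fib}.
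\end{proof}

A move is \emph{neutral} if the new map $f':Y'\to B'$ is toroidal and the natural map $F'\to\beta^*F$ is an isomorphism. All sections of $F$ then lift, and $F$-independence is preserved. Combinatorial blow ups of $Y$ are neutral.

\begin{Lemma}\label{Neutral}
Suppose given a nonzero ideal $\mathfrak b\subset\cO_{B,b}$ and finitely many pairs of monomials in charts of $Y$. There is a neutral move which makes $\mathfrak b$ monomial on $B'$ and makes each pair comparable.

If $X\to B$ is a second toroidal germ and $\psi:Y\to X$ is a morphism of pairs over $B$, such moves can be made on both germs, with the same $B'$, so that $\psi$ lifts to a morphism of pairs.
\end{Lemma}

\begin{proof}
By (R1) and (R3), for the first assertion it suffices to complete one blow up $B'\to B$, with center $C$, to a neutral move. We may assume that the ideal $I_C$ is locally generated by equations of components and a fixed number $h$ of further coordinates. By (\ref{NF}) and (R3), $I_C\cO_Y$ is simple of codimension $h$ after combinatorial blow ups. Apply Lemma \ref{Simple} to it, obtaining $\beta:Y'\to Y$. Now $I_C\cO_{Y'}$ is generated by a monomial $\epsilon$, so $f$ lifts to a morphism of pairs $f':Y'\to B'$.

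Locally choose logarithmic $1$-forms $\eta_1,\ldots,\eta_d$ on $Y$ such that $f^*\omega_B\wedge\eta_1\wedge\cdots\wedge\eta_d=\omega_Y$. By (\ref{Jac}) and Lemma \ref{Simple}, both $\omega_B$ and $\omega_Y$ acquire the factor $\epsilon^h$. Hence $f'^*\omega_{B'}\wedge\beta^*\eta_1\wedge\cdots\wedge\beta^*\eta_d$ is a unit times $\omega_{Y'}$. So $f'$ is toroidal and the $\beta^*\eta_i$ form a basis of the dual of $F'$. This is neutrality.

For the second assertion, carry out this construction on $X$ and on $Y$. The ideal of each center over $X$ is locally a sum of monomial ideals and ideals of the form $I_C\cO/(\text{monomial})$. Every $I_C$ is monomial on $Y'$. Hence, if $\psi$ has been lifted as a morphism of pairs up to a given stage, the ideal of the next center pulls back to an ideal generated by monomials. Combinatorial blow ups of $Y'$ make it monomial, and $\psi$ lifts one stage further.
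\end{proof}

Suppose that fields $\theta_i\in F_q$ lift through a sequence of neutral moves and fiberwise blow ups, and that $q'$ lies over $q$. The natural map $F'|_{q'}\to F|_q$ takes the value of each lift to the value of $\theta_i$. So \emph{fields which are independent at $q$ have lifts which are independent at $q'$}.

\section{A decomposition of series and stable ideals}\label{Dec}

Fix $q\in K$ and coordinates as in Lemma \ref{Normal}. A \emph{first integral} is a convergent series in $u$ and $v$ in which all exponents of $u$ belong to $\Lambda$. It is annihilated by $F$.

\begin{Lemma}\label{Integral}
Suppose given finitely many first integrals $\gamma$ and finitely many $\delta\in\Lambda$. There are a neighborhood $U$ of $q$ and a nonzero ideal $\mathfrak b\subset\cO_{B,b}$ with the following property. After any neutral move which makes $\mathfrak b$ monomial, at every point $q'\in K'$ over $U$, the $\gamma$ and those $u^\delta$ which are regular at $q'$ are integral over $\cO_{B',b'}$.
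\end{Lemma}

\begin{proof}
Add to the list generators $\delta_1,\ldots,\delta_k$ of the monoid $\Lambda\cap\NN^r$. By (\ref{NF}), a positive power of each $u^\delta$, and of each $c_i+v_i$ with $l_0<i\le l$, is a constant times a quotient $M_1/M_2$ of monomials in $x$. Let $\mathfrak b$ be the product of the ideals $(M_1,M_2)$. After the move, $M_1/M_2$ or its inverse lies in $\cO_{B',b'}$. If the inverse does and $M_1/M_2$ is regular at $q'$, then the inverse is a unit at $q'$, and so at $b'$. Thus all the $v_i$, and the $u^\delta$ regular at $q'$, are integral.

Each $\gamma$ has the form $\Gamma(u^{\delta_1},\ldots,u^{\delta_k},v)$ for a convergent series $\Gamma$. To see this, choose one expression $\sum n_j\delta_j$ for each exponent, and note that its degree is at most a constant times $\sum n_j$. Take $U$ so small that the arguments stay in the domain of convergence of $\Gamma$. It remains to show that an analytic function $\Gamma$ of integral elements $\zeta_j\in\cO_{Y',q'}$ is integral. We may assume $\zeta_j(q')=0$. Weierstrass division of $\Gamma$ by monic polynomials satisfied by the $\zeta_j$ shows that $\Gamma(\zeta)\in\cO_{B',b'}[\zeta]$.
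\end{proof}

For an ideal $I$, let $M_h(I)$ be generated by $I$ and the $h\times h$ determinants $\det(\theta_ig_j)$, with $\theta_i\in F$ and $g_j\in I$. Put $M_0(I)=\cO$. This operation commutes with neutral moves. Since $F$ is closed under brackets, a section of $F$ which preserves $I$ also preserves $M_h(I)$.

We say that $I$ \emph{has level $h$} if $M_h(I)=\cO$. This means that at each $q\in V(I)$ it contains $F$-independent functions $w_1,\ldots,w_h$. Let $F^w\subset F$ be the subbundle, defined near $q$, which annihilates them. When $h$ is fixed we write $\Delta=M_{h+1}$. Computing with a basis of $F^w$ and fields dual to the $w_i$ gives
\begin{equation}\label{Delta}
\Delta J=J+F^w(J)\quad\text{near $q$, for every ideal $J$ containing }w_1,\ldots,w_h.
\end{equation}
We also write $\cD J=M_1(J)=J+F(J)$. Note that $\cD(mJ)=m\cD J$ for a monomial $m$. Since the local rings are noetherian and $K$ is compact, the chain $I\subset\Delta I\subset\Delta^2I\subset\cdots$ is stationary near $K$.

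\begin{Proposition}\label{Stable}
Suppose that $I$ is nonzero of level $h$ and $\Delta I=I$. By neutral moves we can reach that the pull back of $I$ is simple of codimension $h$, with $F$-independent $w_i$. In particular it becomes monomial if $h=0$.
\end{Proposition}

\begin{proof}
Let $q\in K\cap V(I)$, and include $F$-independent $w_1,\ldots,w_h\in I_q$ among the coordinates of Lemma \ref{Normal}. By (\ref{Delta}), $I_q$ is stable under the $\theta_\lambda$ and the $\partial/\partial w_j$ with $j>h$. It is generated by $w_1,\ldots,w_h$ and series $g$ not involving these variables. Decompose such a series as
$$
g=\sum_{\chi,\kappa}g_{\chi,\kappa}(u,v)\,w^\kappa,
$$
where all exponents of $u$ in $g_{\chi,\kappa}$ lie in the class $\chi\in\ZZ^r/\Lambda$.

Ideals of $\cO_{Y,q}$ are closed in the topology of the maximal ideal $\mathfrak m$. The identity $g|_{w=0}=\sum_\kappa(-w)^\kappa\partial_w^\kappa g/\kappa!$, applied to $g$ and its derivatives, therefore shows that the coefficient of each $w^\kappa$ is in $I_q$. On $\cO_{Y,q}/\mathfrak m^N$ the $\theta_\lambda$ act diagonally, and their joint eigenspaces correspond to the classes $\chi$. Hence each $g_{\chi,\kappa}$ is in $I_q$. So in a chart around $q$, the ideal $I$ is generated by $w_1,\ldots,w_h$ and finitely many nonzero series $g(u,v)$, possibly none, each belonging to one class. The set $\chi\cap\NN^r$ has finitely many minimal elements $\delta_j$. Thus each generator is a finite sum
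$$
g=\sum_ju^{\delta_j}\gamma_j,
$$
where the $\gamma_j$ are first integrals and $\delta_i-\delta_j\in\Lambda$.

Apply Lemma \ref{Integral} to the $\gamma_j$ and the $\delta_i-\delta_j$, and cover $K\cap V(I)$ by finitely many of the resulting neighborhoods. By Lemma \ref{Neutral}, make the product of the ideals $\mathfrak b$ monomial and make the $u^{\delta_j}$ pairwise comparable. At each $q'\in K'$ over one of the neighborhoods, each $g$ is now a monomial times a nonzero element $\zeta$ integral over $\cO_{B',b'}$. Near $q'$, the element $\zeta$ divides a nonzero element of $\cO_{B',b'}$, namely the constant term of an integral equation of least degree. By compactness, a single nonzero element serves for all $q'$ and all $g$. A second neutral move makes it a monomial, and then each $g$ is a monomial. A third makes these monomials comparable.
\end{proof}

This proof consists of three applications of Lemma \ref{Neutral}. It may therefore be carried out in the situation of the second part of that lemma, on either germ, and the compact sets may be decreased after each move.

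\begin{Proposition}\label{Root}
Suppose that $g$ is a function on $Y$ such that the ideal $F(g)$ is monomial or zero. By a neutral move we can reach the following situation. There is a monic polynomial $P\in\cO_{B,b}[z]$ such that, for every $q\in K$, some $\gamma\in\cO_{Y,q}$ satisfies
$$
P(\gamma)=0,\qquad F(\gamma)=0,\qquad g-\gamma\in F(g).
$$
\end{Proposition}

\begin{proof}
Expand $g$ at $q$ in the coordinates of Lemma \ref{Normal}. Let $\gamma$ be the sum of the terms which do not involve $w$ and whose exponent of $u$ is in $\Lambda$. The fields $\theta_\lambda$ and $w_j\partial/\partial w_j$ multiply each term by a constant, and for a term of $g-\gamma$ one of these constants is nonzero. Hence $g-\gamma\in F(g)$ near $q$. Cover $K$ by finitely many neighborhoods as in Lemma \ref{Integral} and apply Lemma \ref{Neutral}. At each point of $K'$ one of the $\gamma$ then satisfies a monic equation, which also holds nearby. Take for $P$ the product of finitely many of these polynomials.
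\end{proof}

\section{Principalization along a compact fiber}\label{SecPrinc}

A sequence of neutral moves and fiberwise blow ups is \emph{admissible} for $I$ if the ideal of each fiberwise center contains the current transform of $I$. Here the transform under a neutral move is the pull back, and under a fiberwise blow up it is the pull back divided by $e$. The final transform is thus $I\cO'/\epsilon$, where the monomial $\epsilon$ depends only on the sequence. A sequence admissible for $I$ is admissible for every smaller ideal. By Lemma \ref{Fib} it preserves the property of having level $h$.

Let $\Sym_q(I)=\{\theta\in F_q\mid\theta I_q\subset I_q\}$, and let $s_q(I)$ be the dimension of its image in $F|_q$. If an element of $\Sym_q(I)$ lifts, then the lift preserves the transform of $I$, because it preserves $(\epsilon)$. A \emph{resolution} of $I$ is an admissible sequence which ends with the unit ideal, and through which every element of $\Sym_q(I)$ lifts, for all $q\in K$.

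\begin{Theorem}\label{Princ}
Suppose that $f$ is a toroidal germ and $I$ is a nonzero ideal on $Y$. Then a resolution of $I$ can be reached. In particular, $I$ becomes monomial while $f$ remains toroidal.
\end{Theorem}

The proof needs two lemmas.

\begin{Lemma}\label{New}
Suppose that $T$ is an ideal, $q\in K\cap V(T)$, and $\theta\in F_q$ is such that $\theta(t_0)$ is a unit for some $t_0\in T_q$. Let $q'$ lie over $q$ on a resolution of $T$. Then for some $t\in T_q$ the lift of $t\theta$ has nonzero value in $F'|_{q'}$, and this value maps to zero in $F|_q$.
\end{Lemma}

\begin{proof}
Every $t\theta$ with $t\in T_q$ preserves $T$, and so it lifts. Its value in $F|_q$ is zero. For each $t$, one of $\theta(t)$ and $\theta(t+t_0)$ is a unit. Hence $T_q$ is generated by elements $t$ for which $\theta(t)$ is a unit. One of them generates the monomial ideal $T\cO'$ at $q'$. Then $dt/t$ is a logarithmic form at $q'$, and its value on the lift of $t\theta$ is the unit $\theta(t)$.
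\end{proof}

\begin{Lemma}\label{Transfer}
Suppose that $I\subset\tilde I$, that $I$ has level $h$, and that $w_1,\ldots,w_h\in I_q$ are $F$-independent. Suppose that $\tilde I_q$ is obtained from $I_q$ by $a$ applications of the operation $J\mapsto J+G(J)$, where $G\subset F^w_q$. Consider a sequence admissible for $\tilde I$ which transforms $\tilde I$ into the unit ideal, and through which $G$ lifts. Then the transform $I'$ of $I$ satisfies $\Delta^aI'=\cO'$ at all points over $q$.
\end{Lemma}

\begin{proof}
We need only consider a point of $V(I')$. There the $w_i'=w_i/\epsilon$ are $F'$-independent. For $\theta\in G$ we have $\theta w_i'=-w_i'\,\theta(\epsilon)/\epsilon\in(w_i')$. So $\theta$ is the sum of a section of $(F')^{w'}$ and a section of $(w')F'$. By (\ref{Delta}), $\theta J'\subset\Delta J'$ for every ideal $J'\supset I'$. Since
$$
\theta(g)/\epsilon=\theta(g/\epsilon)+(g/\epsilon)\,\theta(\epsilon)/\epsilon,
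$$
the transform of $J+G(J)$ lies in $\Delta$ of the transform of $J$, at each of the $a$ stages. Hence $\Delta^aI'$ contains the transform of $\tilde I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Princ}]
Let $\mathrm P(h,s)$ be the theorem for ideals of level $h$ with $s_q(I)\ge s$ for all $q\in K\cap V(I)$. We want $\mathrm P(0,0)$. If $h>d$ or $s>d$, then $K\cap V(I)$ is empty and there is nothing to prove. So it suffices to deduce $\mathrm P(h,s)$ from $\mathrm P(h+1,0)$ and $\mathrm P(h,s+1)$.

The sequences below are admissible for $I$, and $\Sym_q(I)$ lifts through them. They therefore preserve the hypotheses of $\mathrm P(h,s)$.

\smallskip\noindent
\emph{Step 1: we reach $\Delta^aI=\cO$ for some $a$.} Choose $a$ such that $\tilde I=\Delta^aI$ satisfies $\Delta\tilde I=\tilde I$. Apply Proposition \ref{Stable} and then Lemma \ref{Simple} to $\tilde I$. A field which preserves a simple ideal preserves the ideals of the centers in Lemma \ref{Simple}. So we obtain a resolution of $\tilde I$. For $q\in V(I)$, both $\Sym_q(I)$ and $F^w_q$ preserve $\tilde I$, and hence they lift. Lemma \ref{Transfer}, with $G=F^w_q$, shows that $\Delta^aI'=\cO'$.

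\smallskip\noindent
\emph{Step 2: if $\Delta^aI=\cO$ with $a\ge1$, we reach $\Delta^{a-1}I=\cO$.} Put
$$
T=\Delta^{a-1}I,\qquad I_j=\sum_{i=0}^{j}T^i\,\Delta^iI,\qquad \tilde I=I_{a-1}.
$$
Then $T$ has level $h+1$ and $I+T^a\subset\tilde I\subset T$. Both $T$ and $\tilde I$ are preserved by $\Sym_q(I)$. For $q\in K\cap V(I)$ let $G=T_qF^w_q$. Clearly $G$ preserves $T$. By (\ref{Delta}) and the Leibniz rule,
$$
I_j+G(I_j)=I_{j+1}\quad\text{at }q.
$$
Since $I_a=I_{a-1}+T^a=I_{a-1}$, it follows that $G$ preserves $\tilde I$.

Resolve $T$, using $\mathrm P(h+1,0)$. This sequence is admissible for $\tilde I$, and both $G$ and $\Sym_q(I)$ lift. Let $\tilde I'$ be the transform of $\tilde I$, and let $q'\in K'\cap V(\tilde I')$. The image $q$ of $q'$ lies in $V(\tilde I)=V(T)\subset V(I)$. Since $\Delta T=\cO$, some $\theta\in F^w_q$ satisfies the hypothesis of Lemma \ref{New}. The field $t\theta\in G$ given by that lemma, together with $s$ elements of $\Sym_q(I)$ independent at $q$, lift to $s+1$ fields which are independent at $q'$. All of them preserve $\tilde I'$. Thus $s_{q'}(\tilde I')\ge s+1$.

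Now resolve $\tilde I'$, using $\mathrm P(h,s+1)$. The lifts of $G$ and $\Sym_q(I)$ preserve $\tilde I'$, so they lift again. By Lemma \ref{Transfer}, applied to the composite sequence, the transform $I''$ of $I$ satisfies $\Delta^{a-1}I''=\cO''$.

\smallskip
Repeating Step 2 until $a=0$ gives a resolution of $I$.
\end{proof}

The ideal $F(g)$ needs a separate argument, because $F$ changes under fiberwise blow ups.

\begin{Proposition}\label{Prep}
Suppose that $g$ is a function on $Y$ such that $F(g)$ is nonzero. By neutral moves, and fiberwise blow ups with centers over $V(F(g))$, we can reach that $F'(g)$ is monomial.
\end{Proposition}

\begin{proof}
For an ideal $N$ put $\Sym_q(N,g)=\{\theta\in\Sym_q(N)\mid\theta g\in N_q\}$. We prove the following statement by descending induction on $s$.

\smallskip\noindent
$\mathrm Q(s)$: \emph{Suppose that $N$ is nonzero or is the zero ideal, that $J=N+F(g)$ is nonzero, and that $\Sym_q(N,g)$ has an image of dimension at least $s$ in $F|_q$ for all $q\in K\cap V(N)$. Then we can reach that $N\cO'+F'(g)$ is monomial, by neutral moves and fiberwise blow ups through which all $\Sym_q(N,g)$ lift. The fiberwise centers lie over $V(N)$, and over $V(J)$ if $N=0$.}
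\smallskip

The proposition is $\mathrm Q(0)$ with $N=0$. In this proof ideals are pulled back without division. The hypothesis on $s$ persists whenever $\Sym_q(N,g)$ lifts. By Theorem \ref{Princ} we may thus assume that $N$ is monomial or zero, so that $F(N)\subset N$. If $s\ge d$, then $\Sym_q(N,g)=F_q$ on $K\cap V(N)$ by Nakayama's lemma. Hence $J=N$, and we are done. Assume that $s<d$ and that $\mathrm Q(s+1)$ holds.

By Proposition \ref{Stable} with $h=0$, we may assume that $\cD^aJ$ is a monomial ideal $(m)$ for some $a$. It suffices to show that $a$ can be lowered if $a\ge1$. Put
$$
T=\cD^{a-1}(J/m),\qquad N_1=N+\sum_{i=0}^{a-1}T^{i+1}\,\cD^iJ .
$$
Then $\cD T=\cO$ and $V(T)\subset V(J)\subset V(N)$. If $\theta\in\Sym_q(N,g)$ and $\xi\in F_q$, then $\theta\xi g=\xi\theta g+[\theta,\xi]g\in J$. So $\theta$ preserves $J$, $T$ and $N_1$, and it lies in $\Sym_q(N_1,g)$.

Let $G=T_qF_q$. We have $N+G(g)=N+TJ$, and $a-1$ applications of $I\mapsto I+G(I)$ to this ideal give $N_1$. One more application adds $T^{a+1}m=T^a\cD^{a-1}J$, which is already in $N_1$. Hence $G\subset\Sym_q(N_1,g)$.

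Resolve $T$ by Theorem \ref{Princ}. Both $G$ and $\Sym_q(N,g)$ lift. At a point over $q\in V(T)$, Lemma \ref{New} shows, as in Step 2 above, that their lifts span a space of dimension at least $s+1$. If $q\notin V(T)$, then $G=F_q$, and the lifts span a space of dimension $d\ge s+1$. We can therefore apply $\mathrm Q(s+1)$ to $g$ and the pull back of $N_1$. After this, $J_1'=N_1\cO'+F'(g)$ is monomial, and $G$ and $\Sym_q(N,g)$ have lifted to sections of $F'$.

Let $J'=N\cO'+F'(g)$. It contains $N+G(g)$, so $\cD^{a-1}J'$ contains $N_1$. Since the monomial ideal $J_1'$ is $\cD$-stable and contains $J'$, we get
$$
J_1'=N_1\cO'+J'\subset\cD^{a-1}J'\subset J_1'.
$$
Thus $a$ has been lowered. The assertion on centers follows because $N_1$ and $J'$ contain $N+TJ$, whose zero set is $V(J)$.
\end{proof}

\section{Monomialization}\label{Mon}

\begin{Proposition}\label{Curve}
Suppose that $f:Y\to B$ is a toroidal germ, and that $g$ is a function vanishing on $K$ such that $F(g)$ is nonzero. Then a toroidal germ can be reached from the germ $\psi=(f,g):Y\to B\times\kk$.
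\end{Proposition}

\begin{proof}
A move on $f$ gives a move on $\psi$, by taking the product of the target with $\kk$. By Propositions \ref{Prep} and \ref{Root}, we may assume that $F(g)$ is monomial and that there is a polynomial $P$ as in Proposition \ref{Root}, of degree $N$. We call this the initial stage. Give $X=B\times\kk$ the boundary pulled back from $B$, let $z$ be the coordinate on $\kk$, and let $R$ be the product of $P(z)$ and its derivatives $P^{(j)}(z)$ for $1\le j\le N$.

We maintain the following situation. Both $Y$ and $X$ are toroidal over $B$, the bundle $F_X$ has rank one, and $\psi$ is a morphism of pairs over $B$ which takes $K$ to a point $p$. Moreover the ideal $J$ defined by
$$
d\psi(F_Y)=J\cdot\psi^*F_X
$$
is monomial. If $\theta$ generates $F_X$ at $p$, then
\begin{equation}\label{Chain}
F_Y(\xi)=J\cdot\theta(\xi)\qquad\text{for all }\xi\in\cO_{X,p}.
\end{equation}
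Neutral moves are made on $X$ and $Y$ together, by Lemma \ref{Neutral}, after which we pass to any point over $p$. They replace $J$ by its pull back. If $J=\cO$, then $\psi$ is toroidal.

\smallskip\noindent
\emph{Step 1: we make $R$ a monomial at $p$.} Let $a$ be the least integer such that $\cD^a(R)$ is $\cD$-stable at $p$. Neutral moves do not increase $a$. By Proposition \ref{Stable} on $X$, we may assume that $\cD^a(R)$ is generated by a monomial $m_0$. If $a=0$, Step 1 is complete. Otherwise write $R=m_0Q$ and $\tau=\theta^{a-1}Q$. By minimality of $a$, the function $\tau$ vanishes at $p$ and $\theta\tau$ is a unit. So $F_Y(\tau)=J$, and the ideal $(\tau)+J$ on $Y$ is $\cD$-stable. By Proposition \ref{Stable} on $Y$, we may assume that it is a monomial ideal $(m)$. These moves preserve the stated properties of $\theta$, $Q$ and $\tau$.

Locally on $Y$ write $\tau=mw$. The ideals $(w)$ glue. Let $H$ be their zero set. At a point of $H$ we have $(m)=(mw)+J$, so $F_Y(\tau)=J=(m)$. Therefore $w$ is $F_Y$-independent there. Add $\{\tau=0\}$ to the boundary of $X$, and add $H$ to the boundary of $Y$. By Lemma \ref{Fib}, both remain toroidal over $B$, and $\psi$ remains a morphism of pairs.

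The new $F_X$ is generated by $\tau\theta$. Off $H$ the bundle $F_Y$ is unchanged, and (\ref{Chain}) shows that the new $J$ is the monomial ideal $J/m$. At a point of $H$, choose $\eta$ in the old $F_Y$ with $\eta\tau=m$. Then $w\eta$ is in the new $F_Y$ and $w\eta(\tau)=\tau$, so the new $J$ is the unit ideal. In all cases the new $J$ is monomial and contains the old one.

With the new $F_X$,
$$
\cD^{a-1}(R)=m_0\,(Q,\ \tau\theta Q,\ \ldots,\ \tau^{a-1}\theta^{a-1}Q).
$$
The last generator in the parentheses is $\tau^a$, which divides $\tau^a\theta^aQ$. So this ideal is $\cD$-stable, and $a$ has dropped. Step 1 therefore ends.

\smallskip\noindent
\emph{Step 2: now $J=\cO$.} Let $q\in K$. If $q$ lies over one of the hypersurfaces $H$, then $J_q$ is the unit ideal by Step 1. Otherwise $F_Y$ is, near $q$, the pull back of the initial $F_Y$. So there is a root $\gamma\in\cO_{Y,q}$ of $P$ such that $\ell=g-\gamma$ is nonzero and
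\begin{equation}\label{Ell}
\ell\in F_Y(g)=J\cdot\theta(z).
\end{equation}
Each $P^{(j)}(z)$ divides $R$, and so is a monomial on $X$. Therefore it divides $\theta(P^{(j)}(z))=P^{(j+1)}(z)\theta(z)$. Hence the functions
$$
c_j=\theta(z)^jP^{(j)}(z)/P(z)
$$
are regular at $p$, and $c_0=1$. Taylor's formula gives $0=P(\gamma)=\sum_j(-\ell)^jP^{(j)}(g)/j!$. Put $\zeta=\theta(z)/\ell$ and multiply by $\zeta^N/P(g)$, to obtain
$$
\sum_{j=0}^N\frac{(-1)^j}{j!}\,c_j\,\zeta^{N-j}=0.
$$
Since $\cO_{Y,q}$ is normal, $\zeta$ is regular at $q$. By (\ref{Ell}), $\ell\in J\ell$, so $J_q$ is the unit ideal.
\end{proof}

\begin{Theorem}\label{Germ}
Suppose that $\phi:(Y,K)\to(X,p)$ is a germ of generic rank $\rho$, and that $\cI$ is a nonzero ideal on $Y$. We can reach that $\phi$ is a toroidal map $(Y,D)\to(Z,E)$ to a submanifold $Z\subset X$ of dimension $\rho$, and that $\cI$ is monomial. If $\rho=\dim X$ and $\cI=\cO_Y$, we can reach in addition that $D=\phi^{-1}(E)$, and that $D$ and $E$ contain all exceptional divisors.
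\end{Theorem}

\begin{proof}
By (R1), make $\cI$ monomial. It stays monomial in what follows. Let $n=\dim X$. Since $K$ is covered by finitely many charts, after a general linear change of the coordinates $x_1,\ldots,x_n$ at $p$ the map $(x_1,\ldots,x_\rho)\circ\phi$ has generic rank $\rho$.

We show by induction on $k\le\rho$ that we can reach the following situation: the target is $B\times\kk^{n-k}$, where $B$ is obtained from $\kk^k$ by local blow ups, and $\phi=(f,x_{k+1},\ldots,x_n)$ with $f$ toroidal. For $k=0$, take $B$ to be a point. If $k<\rho$, then $(f,x_{k+1})$ has generic rank $k+1$, so $F(x_{k+1})$ is nonzero. Apply Proposition \ref{Curve}, and take the product of its targets with $\kk^{n-k-1}$. This completes the induction, and it proves the first assertion when $\rho=n$.

Suppose that $\rho<n$ and $k=\rho$. Then $F(x_j)=0$ for $j>\rho$. By Proposition \ref{Root}, we reach that $P_j(x_j)=0$ on $Y$ for monic polynomials $P_j$ over $\cO_{B,b}$. So $\phi$ factors through the reduced germ $Z$ defined by these equations, which has pure dimension $\rho$. Apply (R2) to $Z$. Each center has dimension less than $\rho$, so its ideal pulls back to a nonzero ideal on $Y$. By (R1) we make this ideal monomial and lift $\phi$. The lift factors through the strict transform of $Z$. We may thus assume that $Z$ is a submanifold.

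Now apply the case already proven to $Y\to Z$. The blow up of $Z$ along $C$ is the strict transform of $Z$ in the blow up of $X$ along $C$, and the two ideals of $C$ have the same pull back to $Y$. So these moves extend to moves on $Y\to X$. Successors at points outside the strict transform have an empty compact set. This proves the first assertion.

Finally, suppose that $\rho=n$ and $\cI=\cO_Y$, and start with $D=\emptyset$. The exceptional divisors are in the boundaries by construction. Every component created on the source lies over the old boundary, over a nowhere dense submanifold of the target, or over the set $V(F(g))$ of Proposition \ref{Prep}. Outside the boundary, that set consists of critical points of $\phi$. By induction, the restriction of $\phi$ to each component has rank less than $n$ everywhere. If some $u_j$ occurred in none of the monomials of (\ref{NF}), the restriction to $\{u_j=0\}$ would have generic rank $n$. Hence $D=\phi^{-1}(E)$.
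\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For $p\in X$, consider the germ along the compact set $K_p=K\cap\phi^{-1}(p)$. We claim that $p$ has a neighborhood $U$ such that the theorem holds for every compact $L\subset U$. This suffices, since any compact set is a finite union of such sets.

We argue by induction over the class of germs from which the conclusion of Theorem \ref{Germ} can be reached. By properness, every neighborhood of $K_p$ contains $K\cap\phi^{-1}(U)$ for $U$ small. Thus shrinking the germ is a step of type (c). If the conclusion of Theorem \ref{Germ} holds along $K_p$, it holds nearby, and one such step proves the claim. The same applies if $K_p$ is empty.

Otherwise we perform, after a step (c), a move $Y'\to Y$, $\alpha:X'\to X$ all of whose successors satisfy the claim. The compact set $\alpha^{-1}(p)$ is covered by finitely many of the corresponding neighborhoods $U_j$. Choose $U$ with $\alpha^{-1}(U)\subset\bigcup U_j$. For compact $L\subset U$, the set $\alpha^{-1}(L)$ is a finite union of compact sets, each contained in some $U_j$. Compose the move with the transformations for these sets. Property 2) follows because blow ups are surjective.
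\end{proof}

\begin{proof}[Proof of Corollary \ref{Proper}]
Take $K=Y$ and $\cI=\cO_Y$. Then $K_i=Y_i$, so $\phi_i$ is proper. By 3), the map $Y_i\setminus D_i\to Y\times_X(X_i\setminus E_i)$ is an open embedding. Given a point $(y,x)$ of its target, $y$ lifts through each step to a point over the image of $x$. Indeed (a) is surjective, (b) is an isomorphism at the image of $x$, and (c) removes only whole fibers. So the map is surjective.
\end{proof}

\begin{Remark}\label{Etoile}
Let $\kk=\CC$. Given an \'etoile \cite{H2} over $X$, we may follow its centers in choosing successors. This gives one transformation, whose target belongs to the \'etoile, which makes $\phi$ monomial at all points of the transform of $K$.

Given instead an \'etoile over $Y$ with center in $K$, we follow the images of its centers. We arrive at the form (\ref{NF}) for $Y\to Z$ at the center $q$. If $l_0<l$, some nontrivial quotient of monomials in $x_1,\ldots,x_l$ is a unit at $q$. Make its numerator and denominator comparable by combinatorial blow ups of $Z$, lifted as in Lemma \ref{Neutral}. The quotient is then a unit on the new target. By (\ref{Jac}), the exponent vectors of $x_1,\ldots,x_l$ there span a space whose dimension is the new value of $l$. So $l$ has dropped. Eventually $l_0=l$, and $\phi$ is monomial in centered coordinates. This is the conclusion of \cite[Theorem 1.2]{C1}.
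\end{Remark}

\begin{Remark}\label{Sing}
Suppose that $Y$ and $X$ are reduced complex spaces, or that $Y$ is a real manifold and $X$ is a reduced real space. Suppose that no component of $Y$ is mapped into the singular locus of $X$. (This is necessary if a smooth $X_i$ is to be openly embedded in $X$ near the general points of the image.) Resolve $Y$ and $X$ by blow ups with smooth centers over their singular loci, and lift $\phi$ by (R1). Theorem \ref{Main} then applies to each component of the resolved source.
\end{Remark}

\section{The necessity of localization}\label{Ex}

We prove Theorem \ref{Sharp}. The map $\phi$ folds along $S=\{w=0\}$, and the image of $S$ crosses itself along a set which is transcendental, as in Osgood's example \cite{Os}. Assume that all the $\beta_i$ are global, or that all the $\alpha_i$ are global. Work in a small neighborhood of $0$, and omit centers of codimension one.

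In the first case, let $A$ be the set of points of $S$ which lie in the image of a center of some $\beta_i$. In the second, let $A$ be the set of points of $S$ which $\phi$ maps into the image of a center of some $\alpha_i$. The map $\phi|_S$ is an immersion where $2au\ne b$. So in both cases $A$ is closed and subanalytic, of real dimension at most $3[\kk:\RR]$. An analytic arc in $S$, defined on a real interval and not contained in $A$, meets $A$ for only a discrete set of parameters. This follows by lifting the arc, or its image, through one blow up at a time.

Put $\sigma(u,u')=(\sin u-\sin u')/(u-u')$, an entire function, and
$$
\omega(a,u,u')=\big(a,\ a(u+u'),\ a\sigma(u,u'),\ u,\ 0\big)\in S.
$$
Then $\phi\omega(a,u,u')=\phi\omega(a,u',u)$. If $a(u-u')\ne0$, then at each of these two points $(a,b,c,x_4,w)$ are coordinates, where $x_4=au^2-bu$. In them $\phi$ is a fold, $x_5=G(a,b,c,x_4)+w^2$. We call the germ $\{x_5=G\}$ the \emph{sheet} of the point. The derivative $\partial G/\partial c$ is $-u$ for one sheet and $-u'$ for the other. So the two sheets are distinct.

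\begin{Lemma}\label{Arc}
There is an analytic arc $\lambda(\tau)$ in $S$, with $\lambda(0)=0$, such that for small real $\tau\ne0$ the points $\lambda(\pm\tau)$ are not in $A$, and are fold points with the same image and distinct sheets.
\end{Lemma}

\begin{proof}
Fix a small closed box $Q=\{|a|,|b|,|c|,|u|\le\eta\}$ in $S$. The fibers of the projection of $A\cap Q$ to $(a,c,u)$ have a bounded number of connected components \cite{BM1}. By dimension, they are finite over a dense set. So they have at most $N$ points over a dense set, for some $N$. Let
$$
\Omega=\{|a|<\delta,\ |u|<\eta,\ |u'|<(N+2)\pi\},
$$
with $\delta$ so small that $\omega(\Omega)\subset Q$. The function $\sigma(0,u')$ has simple zeros at $\pi,\ldots,(N+1)\pi$. Hence, for every $(a,c,u)$ near $(\delta/2,0,0)$, the equation $a\sigma(u,u')=c$ has $N+1$ solutions $u'$, and these give distinct values of $b$. Thus $\omega(\Omega)\not\subset A$.

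Using segments in the convex set $\Omega$, we see that the complement of $\omega^{-1}(A)$ is dense. Choose in it a small point $(a_0,u_0,u_0')$ with $a_0(u_0-u_0')\ne0$. Put $s_0=(u_0+u_0')/2$, $d_0=(u_0-u_0')/2$ and
$$
\lambda(\tau)=\omega(a_0\tau^2,\ s_0\tau^2+d_0\tau,\ s_0\tau^2-d_0\tau),\qquad|\tau|<2.
$$
Since $\lambda(1)\notin A$, this arc meets $A$ discretely, and it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}]
Each $\phi_i$ has generic rank $5$. In a chart as in Definition \ref{DefMon}, its critical set is a union of coordinate hyperplanes, each of which is mapped into a coordinate hyperplane.

Suppose that all the $\beta_i$ are global. For some $i$ we have $\lambda(\tau)\in\beta_i(K_i)$ for a sequence of nonzero values $\tau\to0$. Then the lift $\lambda'$ of $\lambda$ satisfies $\lambda'(0)\in K_i$. For small $\tau\ne0$, the map $\beta_i$ is a local isomorphism at $\lambda'(\pm\tau)$. A fold is flat, so an ideal on its target which becomes invertible on its source is invertible. Applying this to the blow ups of $\alpha_i$ in turn, we find that $\phi_i\lambda'(\tau)=\phi_i\lambda'(-\tau)$ and that $\alpha_i$ is a local isomorphism at this point.

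Take a monomial chart at $\lambda'(0)$. The arc $\lambda'$ lies in the critical set of $\phi_i$, and so in one of its hyperplanes. At the fold points $\lambda'(\pm\tau)$ the critical set is smooth, so it equals that hyperplane. Both sheets then lie in one coordinate hyperplane of $X_i$, and they coincide. This is a contradiction.

Suppose that all the $\alpha_i$ are global, with $X_i$ open in a sequence of blow ups $\overline X_i$ of a neighborhood of $0$. By (R1), there is a sequence of blow ups $S_i\to S$, with centers over $A$, such that $\phi|_S$ lifts to a map $S_i\to\overline X_i$. Let $\lambda_i$ be the lift of $\lambda$ to $S_i$, and let $p_i\in\overline X_i$ be the image of $\lambda_i(0)$. Cover $K_i\cap\phi_i^{-1}(p_i)$ by finitely many monomial charts. Near $p_i$, the images of the critical points of $\phi_i$ in $K_i$ then lie in finitely many smooth hypersurfaces.

Fix a small $\tau\ne0$. The maps $\overline X_i\to\kk^5$ are isomorphisms over a neighborhood of $\phi\lambda(\tau)$. Every point of $S$ near $\lambda(\tau)$ is critical for $\phi$, so it is the image of a critical point of some $\phi_i$ in $K_i$. Thus the sheet of $\lambda(\tau)$ is covered by our finitely many hypersurfaces, and so it lies in one of them, say $H\subset\overline X_i$. The equation of $H$ vanishes on $S_i$ near $\lambda_i(\tau)$. If $\tau$ is small enough, this equation is analytic on a connected neighborhood of $\lambda_i(0)$ which contains $\lambda_i(\pm\tau)$. It therefore vanishes near $\lambda_i(-\tau)$ as well. Again the two sheets coincide, a contradiction.
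\end{proof}

Replacing each of the five variables by its sine gives a proper map from the real five-dimensional torus to $\RR^5$ for which the same conclusion holds at the origin.

\end{document}
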